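# non(𝓜) = ℵ₁ is Π₂-compact and non(𝓝) = ℵ₁ is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** An oracle c.c.c. iteration keeps a set of ℵ₁ reals non-meagre, and its random version keeps one non-null. We ask whether the Π₂ statements about H(ℵ₂) compatible with such a set all hold in one canonical model, in the sense of Shelah and Zapletal. In §1 we show that for category they do. In §2 we show that for measure they do not: a Π₂ sentence can be forced together with non(𝓝) = ℵ₁ which, if the non-stationary ideal is saturated, makes every set of ℵ₁ reals null.

## §0 Introduction

We decide whether the sentences non(𝓜) = ℵ₁ and non(𝓝) = ℵ₁ have canonical models. The oracle c.c.c. of [Sh:f, Ch. IV] carries out ℵ₂ tasks while a set of ℵ₁ reals stays non-meagre. In [Sh:669] Cohen forcing is replaced by other definable forcings, the first example being random forcing. The tasks are typically instances of a Π₂ sentence over (H(ℵ₂), ∈, ω₁, NS), where NS is the non-stationary ideal on ω₁. So one wants a single model in which every such task that can be done at all has been done.

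**0.1 Definition** ([ShZa, 0.1, 0.2]). A sentence φ is *Π₂-compact* if for some σ-closed forcing $P_\varphi$ definable in $L(\mathbb R)$, the following are provable from ZFC + $\mathrm{AD}^{L(\mathbb R)}$:

- (a) $L(\mathbb R)^{P_\varphi}$ satisfies ZFC, φ, $2^{\aleph_0}=\boldsymbol\delta^1_2=\aleph_2$ and "NS is saturated";
- (b) if there is a Woodin cardinal with a measurable above it and φ holds, then every true Π₂ sentence holds in $L(\mathbb R)^{P_\varphi}$.

For trivial φ this is Woodin's $\mathbb P_{\max}$ [Wo]. Shelah and Zapletal prove Π₂-compactness of 𝔵 = ℵ₁ for 𝔵 = 𝔟, 𝔡, cof(𝓜), cof(𝓝), and refute it for cov(𝓜). It fails for CH by [ALM]. For the uniformities, [ShZa] obtains it only for variants of the two sentences. As far as we know, the sentences themselves have remained open.

**0.2 Theorem.** *The sentence non(𝓜) = ℵ₁ is Π₂-compact.*

**0.3 Theorem.** *There is a Π₂ sentence ψ such that:*

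- *(a) a proper forcing, smaller than any inaccessible, forces ψ + non(𝓝) = ℵ₁;*
- *(b) if ψ holds and NS is saturated, then non(𝓝) > ℵ₁.*

*Hence non(𝓝) = ℵ₁ is not Π₂-compact, granted the consistency of infinitely many Woodin cardinals with a measurable above them.*

The negative result uses the saturation clause of 0.1; see 2.10 for what this leaves open.

Where does the difference come from? For category, countably many reals can be merged into one that retains enough of their genericity. This is the idea behind Guzmán's theorem [Gu]. The remaining difficulty is to omit types with no diamond available. We do it by building many iterations at once, continuously in a real parameter, and choosing the parameter last. For measure, we can make any real outside a countable model code that model's ω₁, without making any non-null set null. Saturation turns this into coding on a club, and ω such clubs cover any set of size ℵ₁ by null sets.

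Below, q ≤ p means that q is stronger, μ is Lebesgue measure on $2^\omega$, and χ is a large regular cardinal. Two functions *meet* if they agree at infinitely many places.

## §1 Category

We first recall what we need from [ShZa, §1].

**1.1 Notation.** M denotes a countable transitive model of ZFC with a distinguished Woodin cardinal, and ℚ is the countable stationary tower of M up to that cardinal. A generic G ⊆ ℚ gives an ultrapower embedding k. It sends $\theta=\omega_1^M$ to the Woodin cardinal, and the ultrapower is closed under ω-sequences in M[G]. For S ⊆ θ in M we have S ∈ G iff θ ∈ k(S).

An *iteration* $\langle M_\alpha,G_\alpha,j_{\beta\alpha}\rangle$ repeats this step and takes direct limits. M is *iterable* if all its iterates are well founded. An iteration $j:M\to M_{\omega_1}$ is *full* if $\{\alpha:j_{\beta\alpha}(a)\in G_\alpha\}$ is stationary for all β < ω₁ and $a\in j_{0\beta}(\mathbb Q)$.

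If φ has the Σ₂ form ∃w ∀y ϑ(w,y), a *witness* is a w such that ∀y ϑ(w,y).

The *game* for φ lasts ω₁ rounds. Bad opens with an iterable M and some w which is a witness in M. In each later round a countable iteration $j_{0\gamma}:M\to M_\gamma$ has been built, and play proceeds as follows.

- (a) Bad plays countable transitive models $M_\gamma=N_0\in N_1\in\cdots$ of ZFC with the same ω₁, in each of which $j_{0\gamma}(w)$ is a witness. They come with stationary towers $j_{0\gamma}(\mathbb Q)=\mathbb Q^0\subseteq\mathbb Q^1\subseteq\cdots$ on Woodin cardinals, such that maximal antichains of $\mathbb Q^i$ lying in $N_i$ stay maximal in $\mathbb Q^{i+1}$. He also plays $p\in\bigcup_i\mathbb Q^i$.
- (b) Good plays a filter G on $\bigcup_i\mathbb Q^i$ which contains p and intersects all these antichains.
- (c) Bad prolongs the iteration by countably many steps, the first of which uses $G\cap\mathbb Q^0$.

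Good wins if the final image of w is a witness. He also wins if Bad gets stuck or the iteration is not full.

**1.2 Fact** ([ShZa, Corollary 1.17]). A Σ₂ consequence φ of ◇ is Π₂-compact if ZFC proves:

- (a) if ◇ holds, then Good has a winning strategy;
- (b) if φ holds, M is iterable and w is a witness in M, then j(w) is a witness for some full iteration j of M.

(The third hypothesis there, Lemma scheme 1.10, is a special case of (b).)

**1.3 Definition.** 1) Identify $\omega^{<\omega}$ with ω recursively. We say $f\in\omega^\omega$ *predicts* $h\in\omega^\omega$ if f(h↾n) = h(n) for all large n.

2) A pair $(W,\bar f)$ is a *candidate* if:

- (a) $W\subseteq\omega^\omega$ has size at most ℵ₁ and is closed under joins and Turing reducibility;
- (b) $\bar f=\langle f_\alpha:\alpha<\omega_1\rangle$ is a sequence of members of W;
- (c) each h ∈ W is predicted by $f_\alpha$ for all large α.

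3) A *witness* is a candidate with W non-meagre.

Being a candidate is absolute between transitive models with the same ω₁, and being a witness is Π₁.

**1.4 Claim.** *1) There is a witness iff non(𝓜) = ℵ₁.*

*2) For a candidate $(W,\bar f)$ the following are equivalent:*

- *(a) W is non-meagre;*
- *(b) every $g\in\omega^\omega$ meets $f_\alpha$ for all large α;*
- *(c) every $g\in\omega^\omega$ meets some member of W.*

**Remark.** The implication (a) ⇒ (b) is essentially from [Gu]. The implication (c) ⇒ (a) is the argument of Miller and Bartoszyński (see [BJ, §2.4]); we repeat it to see that it is effective.

*Proof.* 1) Any countable set $\{h_k:k<\omega\}$ is predicted by one function: let $f(t)=h_k(|t|)$ for the least k with $t\subseteq h_k$, if there is one. Given a non-meagre set of size ℵ₁, cover it by an increasing ω₁-chain of countable Turing ideals $W_\alpha$, such that some $f_\alpha\in W_{\alpha+1}$ predicts all members of $W_\alpha$. This gives a witness. The converse is trivial.

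2) (a) ⇒ (b). For comeagrely many h we have h(n) = g(h↾n) infinitely often. Take such an h in W. Every function predicting h meets g.

(b) ⇒ (c) is trivial.

(c) ⇒ (a). The sequences with infinitely many ones are recursively homeomorphic to $\omega^\omega$, so it suffices to show that $W\cap2^\omega$ is non-meagre in $2^\omega$. Let $A\subseteq2^\omega$ be meagre. Fix $x\in2^\omega$ and a partition of ω into intervals $I_k$ such that no member of A agrees with x on infinitely many $I_k$.

Choose b such that each [n, b(n)) includes two of the $I_k$, and let d ∈ W meet b. Put $j_0=0$, $j_{m+1}=j_m+1+\max_{i\le j_m}d(i)$ and $J_m=[j_m,j_{m+1})$. Call m *good* if $J_m$ includes some $I_k$. If d(n) = b(n) and $n\in J_m$, then $[n,b(n))\subseteq J_m\cup J_{m+1}$, so m or m+1 is good. Hence infinitely many m are good.

Let g(n) code a list of n+1 pairs $(m,x{\restriction}J_m)$ with distinct good m ≥ n, and let f ∈ W meet g. We define $y\in2^\omega$ in ω steps. At step n, suppose f(n) codes a list of n+1 pairs (m,u) with distinct m ≥ n and $u\in2^{J_m}$. Take the first pair whose m has not been used, and set $y{\restriction}J_m=u$. On intervals never used, y is 0.

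Since m can be used only at steps n ≤ m, the real y is recursive in f and d, so y ∈ W. It agrees with x on infinitely many $I_k$, so y ∉ A. ∎

**1.5 Claim.** *Under CH, Good has a winning strategy.*

*Proof.* Good assigns each $g\in\omega^\omega$ to a round. Consider the round assigned to g. Let $(W,\bar f)$ be the current image of w, let $\theta=\omega_1^{N_0}$, and put
$$S_{t,v}=\{\alpha<\theta:f_\alpha(t)=v\}\in N_0.$$
We count a non-stationary set as incompatible with every condition.

(∗) If $a\in\mathbb Q^i$ and n < ω, then a is compatible with $S_{t,g(t)}$ for some t > n.

[Why? Otherwise we can define $g'\in N_i$ by letting g′(t), for t > n, be the least v such that a is incompatible with $S_{t,v}$. Take $K\subseteq\mathbb Q^i$ generic over $N_i$ with a ∈ K, and let k be its embedding. By 1.4(2) in $N_i$, there is $\alpha_0<\theta$ such that g′ meets every $f_\alpha$ with $\alpha\ge\alpha_0$. By elementarity g′ meets $k(\bar f)_\theta$. So $S_{t,g'(t)}\in K$ for some t > n, a contradiction.]

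By (∗), Good can play a legal G containing $S_{t,g(t)}$ for infinitely many t. In the next ultrapower, the θ-th term of the image of $\bar f$ then meets g. This real belongs to all later images of W.

So the final image of w is a candidate satisfying 1.4(2)(c), and hence a witness. ∎

**1.6 Crucial Claim.** *Assume non(𝓜) = ℵ₁. If M is iterable and $w=(W,\bar f)$ is a witness in M, then j(w) is a witness for some full iteration j of M.*

*Proof.* A generic ultrapower of M contains an ω-enumeration of the codes of the meagre Borel sets of M, and it regards the image of W as non-meagre. So there is a ℚ-name $\dot c\in M$ which is forced to belong to the image of W and to be Cohen over M. We write ℚ and $\dot c$ also for their images in iterates. In any iteration j, every real $c_\alpha=\dot c[G_\alpha]$ belongs to j(W).

Call $(q,s)\in\mathbb Q\times\omega^{<\omega}$ *free* if for every t ⊇ s some extension of q forces $t\subseteq\dot c$.

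**Fact A.** In every iterate of M:

- (i) for each q there is s such that (q,s) is free;
- (ii) if (q,s) is free, t ⊇ s and D is dense, then there is a free (q′,s′) with q′ ≤ q, q′ ∈ D, $q'\Vdash t\subseteq\dot c$ and s′ ⊋ t.

[Why? If (i) fails, then $\{t:q\Vdash t\not\subseteq\dot c\}$ is dense in $\omega^{<\omega}$, although $\dot c$ is Cohen. For (ii), take q′ ≤ q in D forcing $t\subseteq\dot c$. By (i) there is s′, which we may take longer than t, such that (q′,s′) is free. Necessarily s′ ⊇ t.]

We now split according to the value of 𝔡. A similar division is used for non-meagre free sets in [BZ].

**Case 1: 𝔡 = ℵ₁.** Then cof(𝓜) = max(𝔡, non(𝓜)) = ℵ₁ (see [BJ]). Let $\{A_\alpha:\alpha<\omega_1\}$ be cofinal in the meagre ideal. At stage α start below the condition supplied by the usual bookkeeping for fullness. Apply Fact A ω times, choosing each t to avoid the next nowhere dense piece of $A_\alpha$. This gives a generic $G_\alpha$ with $c_\alpha\notin A_\alpha$. So j(W) is non-meagre.

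**Case 2: 𝔡 > ℵ₁.** Fix a non-meagre set $\{h_\alpha:\alpha<\omega_1\}\subseteq\omega^\omega$. Let $T_\alpha=\omega\times(1+\alpha)$, and call its members *terms*. Fix pairwise disjoint stationary sets $S_\tau$, for $\tau\in T_{\omega_1}$, such that $\tau\in T_\alpha$ whenever $\alpha\in S_\tau$.

By induction on α < ω₁ we choose a set $O_\alpha\subseteq\mathcal P(\omega)$. For each $E\in O_\alpha$ we choose an iteration of M with last model $M^E_\alpha$, prolonging the earlier ones, and a map $\tau\mapsto\tau^E_\alpha$ from $T_\alpha$ onto $M^E_\alpha$. We require:

- (a) the $O_\alpha$ are decreasing $G_\delta$ sets, each containing all finite subsets of ω;
- (b) $j^E_{\beta\alpha}(\tau^E_\beta)=\tau^E_\alpha$ for β < α and $\tau\in T_\beta$;
- (c) for each formula ϑ and terms $\bar\tau$ from $T_\alpha$, the set $\{E\in O_\alpha:M^E_\alpha\models\vartheta(\bar\tau^E_\alpha)\}$ is clopen in $O_\alpha$;
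- (d) if $\beta\in S_\tau\cap\alpha$ and $\tau^E_\beta\in\mathbb Q$, then $\tau^E_\beta\in G^E_\beta$;
- (e) if β < α, then $c^E_\beta(n)=h_\beta(n)$ for all but finitely many n ∈ E.

For α = 0 let $O_0=\mathcal P(\omega)$ and use one fixed enumeration of M. Thus ℚ, $\dot c$ and all finite sequences are denoted by terms not depending on E. At limits take intersections and direct limits. Clause (c) persists by (b) and elementarity.

For the successor step, list $T_\alpha=\{\sigma_k:k<\omega\}$ and order $T_\alpha\times\omega^{<\omega}$ in type ω. Given $E\in O_\alpha$, interpret all terms in $M^E_\alpha$.

Let $(\rho_0,s_0)$ be the first free pair, subject to $\rho_0\le\tau$ if $\alpha\in S_\tau$ and τ denotes a condition. Let $(\rho_{k+1},s_{k+1})$ be the first free pair, if there is one, such that:

- (α) $\rho_{k+1}\le\rho_k$ and $\rho_{k+1}\Vdash s_k\subseteq\dot c$;
- (β) if $\sigma_k$ denotes a dense subset of ℚ, then $\rho_{k+1}\in\sigma_k$;
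- (γ) $s_{k+1}\supsetneq s_k$, and $s_{k+1}(n)=h_\alpha(n)$ for all n ∈ E with $|s_k|\le n<|s_{k+1}|$.

Let $O_{\alpha+1}$ be the set of $E\in O_\alpha$ for which this process never stops.

**Fact B.** $O_{\alpha+1}$ is a $G_\delta$ set containing all finite sets.

[Why? For fixed pairs, each requirement is clopen in E, by (c). Each pair has only finitely many predecessors. So for every finite sequence of pairs, the set of E whose process begins with that sequence is clopen in $O_\alpha$. Hence the set of E whose process lasts k steps is open in $O_\alpha$, and $O_{\alpha+1}$ is $G_\delta$.

If E is finite, extend $s_k$ by the values of $h_\alpha$ to a sequence t whose domain includes E. Fact A(ii) then provides a next pair.]

For $E\in O_{\alpha+1}$ the $\rho_k$ generate a generic filter $G^E_\alpha$, and $c^E_\alpha=\bigcup_ks_k$. So (d) and (e) hold. Let $M^E_{\alpha+1}$ be the ultrapower, and interpret the old terms by (b). The new term (k, 1+α) denotes $\sigma_k[G^E_\alpha]$ if $\sigma_k$ denotes a name forced to lie in the ultrapower, and denotes ∅ otherwise. Every element of $M^E_{\alpha+1}$ is then denoted by a term.

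It remains to check (c). The ultrapower and its embedding are definable in the forcing language. So $M^E_{\alpha+1}\models\vartheta(\bar\tau)$ is expressed, uniformly in E, by a sentence of that language with parameters from $T_\alpha$. It holds iff some $\rho_k$ forces the sentence, and it fails iff some $\rho_k$ forces the negation. Both conditions are open in E, by (c) for α and the proof of Fact B. This completes the induction.

Each $\mathcal P(\omega)\setminus O_\alpha$ is a σ-compact family of infinite sets, so the increasing enumerations of its members are eventually dominated by one function. As 𝔡 > ℵ₁, there is an infinite $E\in\bigcap_{\alpha<\omega_1}O_\alpha$. Let j be the iteration built for this E. It is full by (b) and (d).

Given g, comeagrely many h agree with g at infinitely many points of E. So some $h_\alpha$ does, and by (e) the real $c^E_\alpha\in j(W)$ meets g. By 1.4(2), j(w) is a witness. ∎

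**1.7 Conclusion.** *Theorem 0.2 holds. In particular, assume there is a proper class of Woodin cardinals. Then one forcing extension of $L(\mathbb R)$ satisfies ZFC, non(𝓜) = ℵ₁, and every Π₂ sentence that can be forced together with non(𝓜) = ℵ₁.*

*Proof.* Combine 1.2, 1.4, 1.5 and 1.6. For the second statement, recall that under this assumption $L(\mathbb R)$ satisfies AD and set forcing does not change its theory. ∎

## §2 Measure

**2.1 Definition.** 1) $\mathrm{WO}_\delta\subseteq2^\omega$ is the set of codes of well orders of subsets of ω of type δ, and $\mathrm{WO}=\bigcup_{\delta<\omega_1}\mathrm{WO}_\delta$.

2) $\bar y$ denotes a one-to-one sequence $\langle y_\delta:\delta<\omega_1\rangle$ in $2^\omega$. A Borel function $h:2^\omega\to2^\omega$ *decodes $\bar y$ on S* if $h(y_\delta)\in\mathrm{WO}_\delta$ for all δ ∈ S.

3) For a sequence $\bar h=\langle h_\alpha:\alpha<\omega_1\rangle$ of Borel functions, let
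$$S(\bar y,\bar h)=\{\delta:h_\alpha(y_\delta)\in\mathrm{WO}_\delta\text{ for some }\alpha<\delta\}.$$

4) The sentence ψ says that for every $\bar y$:

- (a) every stationary subset of ω₁ has a stationary subset on which some Borel function decodes $\bar y$;
- (b) for every $\bar h$ there is a club C such that some Borel function decodes $\bar y$ on $C\cap S(\bar y,\bar h)$.

Borel functions are given by codes and NS is a predicate, so ψ is Π₂.

**2.2 Claim.** *If ψ holds and NS is saturated, then every set of ℵ₁ reals is null.*

*Proof.* We first show:

(∗)₁ For every $\bar y$ there is a club C such that $\{y_\delta:\delta\in C\}$ is null.

[Why? By clause (a) of ψ there is a maximal antichain of stationary sets on each of which $\bar y$ can be decoded. By saturation it can be listed in type ω₁, possibly with repetitions, and its diagonal union includes a club. So $S(\bar y,\bar h)$ includes a club for some $\bar h$. By clause (b), one Borel function h decodes $\bar y$ on a club C.

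The coanalytic set $h^{-1}[\mathrm{WO}]$ includes a Borel set B of the same measure. By the boundedness theorem, h[B] codes a bounded set of ordinals. So all but countably many $y_\delta$ with δ ∈ C lie in the null set $h^{-1}[\mathrm{WO}]\setminus B$.]

The same holds for a one-to-one sequence indexed only by a club: restrict it to the limit points of the club, and extend it to ω₁ using the discarded values.

Now let $\langle w_\xi:\xi<\omega_1\rangle$ be one-to-one. For a club C and ξ ≥ min C put $\xi_C=\max(C\cap(\xi+1))$.

(∗)₂ For every club C there is a club C′ ⊆ C such that $\{w_\xi:\xi_C\in C'\}$ is null.

[Why? For δ ∈ C list the countable set $\{\xi:\xi_C=\delta\}$ as $\{\xi(\delta,n):n<\omega\}$, allowing repetitions. Apply (∗)₁ to each sequence $\langle w_{\xi(\delta,n)}:\delta\in C\rangle$ and intersect the resulting clubs.]

Let $C_0=\omega_1$ and $C_{k+1}=C_k'$. If $\xi\ge\min\bigcap_kC_k$, then the ordinals $\xi_{C_k}$ are non-increasing. So for some k we have $\xi_{C_k}=\xi_{C_{k+1}}\in C_{k+1}$. Thus countably many of the null sets from (∗)₂ cover all but countably many $w_\xi$. ∎

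To force ψ we add a continuous function whose digits are randomly chosen colourings. The idea of using such colourings comes from [RoSh], but our trees are of Laver type.

**2.3 Definition.** 1) $\Omega_L$ is the set of functions from $2^L$ to 2, and Ω is the disjoint union of the $\Omega_L$ for L < ω. For $\ell\in\Omega_L$ and $y\in2^\omega$, write ℓ(y) for ℓ(y↾L).

2) A set A ⊆ Ω is *positive* if
$$\bar d(A)=\limsup_L\frac{|A\cap\Omega_L|}{|\Omega_L|}>0.$$
The non-positive sets form an ideal.

3) 𝕃 consists of the trees $p\subseteq\Omega^{<\omega}$ with a stem such that $\mathrm{suc}_p(t)=\{\ell:t^\frown\ell\in p\}$ is positive for every t ∈ p extending the stem. The order is inclusion. We write $q\le_0p$ if q ≤ p and they have the same stem, and $p_t$ for the set of nodes of p comparable with t.

4) If $\langle\ell_n:n<\omega\rangle$ is the generic branch, then $\dot h$ names the Borel function
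$$h(y)(n)=\liminf_m\ell_{\langle n,m\rangle}(y).$$

**2.4 Fact.** 1) If A is positive, then for all but finitely many y both sets {ℓ ∈ A : ℓ(y) = i}, i < 2, are positive.

2) Suppose q ∈ 𝕃 belongs to a transitive model N\* of enough of ZFC, $y\in2^\omega\setminus N^*$ and δ < ω₁. Then some $q'\le_0q$ forces $\dot h(y)\in\mathrm{WO}_\delta$.

3) Suppose A is positive and $B_\ell$ is Borel with $\mu(B_\ell)\le\varepsilon$ for each ℓ ∈ A. Then the Borel set
$$\{x:\{\ell\in A:x\notin B_\ell\}\text{ is not positive}\}$$
has measure at most ε.

4) If D ⊆ 𝕃 is dense open and p ∈ 𝕃, then some $r\le_0p$ *captures* D. This means that every branch of r has an initial segment s with $r_s\in D$.

*Proof.* 1) Suppose $y_1,\dots,y_m$ are distinct and each set $\{\ell\in A:\ell(y_j)=i_j\}$ is non-positive. Then
$$\bar d(A)\le\bar d(\{\ell:\ell(y_j)\ne i_j\text{ for all }j\})=2^{-m}.$$
This bounds m.

2) For each successor set of q, the exceptional points from 1) form a finite Borel set coded in N\*. By Σ¹₁ absoluteness they all lie in N\*, so y is not among them. Fix $u\in\mathrm{WO}_\delta$. At each level ⟨n,m⟩ beyond the stem, keep only the successors ℓ with ℓ(y) = u(n).

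3) Choose $L_0<L_1<\cdots$ along which the density of A is bounded away from 0. Let $\phi_j(x)$ be the fraction of those $\ell\in A\cap\Omega_{L_j}$ with $x\in B_\ell$. Then $\int\phi_j\,d\mu\le\varepsilon$, and $\phi_j\to1$ on the displayed set. Apply Fatou's lemma.

4) Call a node t extending the stem *good* if some $r\le_0p_t$ captures D. A node with a positive set of good successors is good. So if the stem is not good, there is $p'\le_0p$ with no good nodes. But the stem of any r ≤ p′ in D is good. ∎

The sets $B^\alpha_t$ in the next proof follow Pawlikowski's argument for Laver forcing [Pa]; see [GNR] for Laver forcing over a coideal. Passing to a Levy collapse over which a given real stays generic is a device of [Sh:630], also used at the end of [Sh:669]. What we add is clause (γ).

**2.5 Crucial Claim.** *Assume:*

- *(a) N ≺ H(χ) is countable with transitive collapse $\bar N$, and x is random over N;*
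- *(b) $\langle p_m,\dot U_m,\varepsilon_m:m<\omega\rangle\in N$, where $0<\varepsilon_m\to0$ and $p_m\in\mathbb L$ forces that $\dot U_m$ is open of measure at most $\varepsilon_m$;*
- *(c) $y\in2^\omega\setminus\bar N[x]$ and δ < ω₁.*

*Then for some m there is an N-generic $q\le p_m$ forcing:*

- *(α) $x\notin\dot U_m$;*
- *(β) x is random over N[G];*
- *(γ) $\dot h(y)\in\mathrm{WO}_\delta$.*

*Proof.* The collapse does not move the members of 𝕃 ∩ N. We identify names and dense sets in N with their images in $\bar N$. Let ℂ be the forcing of $\bar N$ that makes its $2^{\mathfrak c}$ countable.

**Fact A.** There is K ⊆ ℂ, generic over $\bar N$, such that x is random over $\bar N[K]$ and $y\notin\bar N[K][x]$.

[Why? Let 𝔹 be random forcing. The random real added by $\mathbb C*\dot{\mathbb B}$ is random over $\bar N$, and positive Borel sets of $\bar N$ remain positive after ℂ. So this real defines a complete embedding of $\mathbb B^{\bar N}$ into the completion of $\mathbb C*\dot{\mathbb B}$. Take two mutually generic filters for the quotient over $\bar N[x]$. A real lying in both extensions lies in $\bar N[x]$, so one of them omits y.]

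We carry out the following construction inside $\bar N[K]$, for every m. Let $t_0$ be the stem of $p_m$. List the dense open subsets of 𝕃 from $\bar N$ as $\langle D_k:k<\omega\rangle$.

The nice names for reals from $\bar N$ are now countable. So we can choose names $\dot V_k\in\bar N$ for open sets such that:

- (i) $\dot V_0=\dot U_m$;
- (ii) $p_m\Vdash\mu(\dot V_k)\le2^{-k}\varepsilon_m$;
- (iii) every null Borel set named in $\bar N$ is forced to be included in some $\dot V_k$.

Using 2.4(4) in $\bar N$, build level by level a tree $q^*$ with stem $t_0$, together with conditions $r^t\in\mathbb L\cap\bar N$ for $t_0\subseteq t\in q^*$, such that:

- (iv) $r^{t_0}\le_0p_m$ and $r^{t^\frown\ell}\le_0(r^t)_{t^\frown\ell}$;
- (v) $r^t$ captures $D_{|t|-|t_0|}$;
- (vi) $\mathrm{suc}_{q^*}(t)=\mathrm{suc}_{r^t}(t)$.

Then $q^*\in\mathbb L$ and $q^*_t\le r^t$. Capturing is a well-foundedness statement, so it is absolute. Hence in any outer model, for every k, every branch of $q^*$ has an initial segment s with $r^s\in D_k$. In particular $q^*$ is N-generic.

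Let $B^0_t$ be the union of the clopen sets which $r^t$ forces to be included in $\dot V_k$, as k ranges over ω. Then $\mu(B^0_t)\le2\varepsilon_m$ and $B^0_t\subseteq B^0_{t^\frown\ell}$. For each k and each clopen set, the conditions deciding whether that set is included in $\dot V_k$ form one of the listed dense sets. Therefore:

(∗) $q^*$ forces that $\bigcup_k\dot V_k$ is included in the union of the $B^0_t$ along the generic branch.

Now define
$$B^{\alpha+1}_t=\{z:\{\ell\in\mathrm{suc}_{q^*}(t):z\notin B^\alpha_{t^\frown\ell}\}\text{ is not positive}\},$$
taking unions at limits. The operation is monotone and $B^0_t\subseteq B^1_t$, so these Borel sets increase with α. By 2.4(3) they all have measure at most $2\varepsilon_m$. Choose α, countable in $\bar N[K]$, such that $B^{\alpha+1}_t\setminus B^\alpha_t$ is null for every t, and put
$$Z_m=B^\alpha_{t_0}\cup\bigcup_t(B^{\alpha+1}_t\setminus B^\alpha_t).$$
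Then $\mu(Z_m)\le2\varepsilon_m$.

The set $\bigcap_mZ_m$ is null and coded in $\bar N[K]$, so we can fix m with $x\notin Z_m$. Let $q^x$ consist of those $t\in q^*$ such that $x\notin B^\alpha_s$ whenever $t_0\subseteq s\subseteq t$.

We have $t_0\in q^x$. If $t_0\subseteq t\in q^x$, then $x\notin B^{\alpha+1}_t$, so t has a positive set of successors in $q^x$. Thus $q^x$ is a condition below $q^*$. By (∗) it forces $x\notin\bigcup_k\dot V_k$, which gives (α) and (β).

Finally $q^x\in\bar N[K][x]$, and this model omits y. By 2.4(2), some $q\le q^x$ forces (γ). ∎

**2.6 Definition/Fact** ([GK, §2]). Let 𝒞 be the set of sequences f of clopen sets with $\mu(f(n))\le2^{-n}$. For f ∈ 𝒞 write $f\,R_j\,x$ if x ∉ f(n) for all n ≥ j. A real x is random over N iff for each f ∈ 𝒞 ∩ N we have $f\,R_j\,x$ for some j.

A forcing P is *preserving* if the following holds. Suppose that:

- (a) N ≺ H(χ) is countable, P ∈ N, and x is random over N;
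- (b) $\dot f_1,\dots,\dot f_k\in N$ are names for members of 𝒞, and $f^*_1,\dots,f^*_k\in N$;
- (c) $\langle a^m:m<\omega\rangle\in N$ is a decreasing sequence of conditions, and $a^m\Vdash\dot f_i{\restriction}m=f^*_i{\restriction}m$ for all i and m.

Then some N-generic condition below $a^0$ forces that x is random over N[G], and that $f^*_i\,R_j\,x$ implies $\dot f_i\,R_j\,x$ for all i and j.

The preservation theorem proved in [GK] says that a countable support iteration of proper forcings, each with a dense preserving subforcing, has a dense preserving subforcing. Such a forcing keeps every non-null set X non-null: put a name for a null set into N, and choose x ∈ X random over N.

**2.7 Claim.** *1) For every $\bar y$ and every stationary S, 𝕃 forces that $\{\delta\in S:\dot h(y_\delta)\in\mathrm{WO}_\delta\}$ is stationary.*

*2) Given $\bar y$ and $\bar h$, let $\dot T$ be the 𝕃-name for*
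$$\{\delta:\delta\notin S(\bar y,\bar h)\text{ or }\dot h(y_\delta)\in\mathrm{WO}_\delta\}.$$
*Let $\dot{\mathbb S}$ name the closed bounded subsets of $\dot T$, ordered by end extension. Then $\mathbb P(\bar y,\bar h)=\mathbb L*\dot{\mathbb S}$ is proper and preserving. It forces clause (b) of ψ for $\bar y,\bar h$.*

*Proof.* 1) Let p ∈ 𝕃 and let $\dot C$ name a club. Choose N containing $p,\dot C,\bar y$ with δ = N ∩ ω₁ ∈ S. Since $\bar y$ is one-to-one, $y_\delta\notin N$.

Let x be random over a countable model containing N and $y_\delta$. Then $y_\delta\notin\bar N[x]$. Otherwise $y_\delta=f(x)$ for some Borel f ∈ N, and the fibre of f over $y_\delta$ has positive measure. There are only countably many such values, and all of them lie in N.

Apply 2.5 with $p_m=p$ and $\dot U_m=\emptyset$. The resulting q forces $\delta\in\dot C$ and $\dot h(y_\delta)\in\mathrm{WO}_\delta$.

2) By 1), $\dot T$ is forced to be stationary. So $\dot{\mathbb S}$ adds no reals and adds a club included in $\dot T$. This gives the last statement.

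Let $N,x,\dot f_i,f^*_i,a^m$ be as in 2.6, and let δ = N ∩ ω₁. By elementarity we may assume $\bar y,\bar h\in N$. As $\dot{\mathbb S}$ adds no reals, N contains a sequence of conditions $(p_m,\dot s_m)\le a^m$ and 𝕃-names $\dot U_m$ such that
$$(p_m,\dot s_m)\Vdash\dot U_m=\bigcup_{i\le k}\ \bigcup_{n\ge m}\dot f_i(n).$$
Then $p_m\Vdash\mu(\dot U_m)\le(k+1)2^{1-m}$.

Suppose $\delta\in S(\bar y,\bar h)$. Then $h_\alpha(y_\delta)\in\mathrm{WO}_\delta$ for some $h_\alpha\in N$. Since δ is the ω₁ of $\bar N[x]$, it follows that $y_\delta\notin\bar N[x]$, and we apply 2.5 with $y=y_\delta$. If $\delta\notin S(\bar y,\bar h)$, we apply it with any $y\notin\bar N[x]$. In both cases we get m and an N-generic $q\le p_m$ forcing (α), (β) and $\delta\in\dot T$.

In an extension by G ∋ q, take a decreasing sequence in 𝕊 ∩ N[G] which starts at $s_m$ and is generic over N[G]. Its union together with δ is a condition; let $\dot s$ name it. Then $(q,\dot s)$ is N-generic. Since 𝕊 adds no reals, this condition forces that x is random over the extension of N.

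It also forces $\dot f_i{\restriction}m=f^*_i{\restriction}m$, and $x\notin\dot f_i(n)$ for all n ≥ m. So it forces the implications required in 2.6. The case k = 0 gives properness. ∎

**2.8 Conclusion.** *Theorem 0.3 holds.*

*Proof.* Clause (b) is 2.2.

For clause (a), first force CH and $2^{\aleph_1}=\aleph_2$ by the usual σ-closed collapses. Under CH each $\mathbb P(\bar y,\bar h)$ has a dense subset of size ℵ₁. Indeed 𝕃 is proper, so it suffices to use countable names for the second coordinate.

Iterate these forcings for ω₂ steps with countable support. By [Sh:f, Ch. III] the iteration is proper and ℵ₂-c.c., CH holds at intermediate stages, and every subset of ω₁ appears at an intermediate stage. Arrange by bookkeeping that every pair $\bar y,\bar h$ of the final model is treated. Then clause (b) of ψ holds there, by 2.7(2).

For clause (a) of ψ, go to a stage containing $\bar y$ and the given stationary set. By 2.7(1) the next copy of 𝕃 adds the required subset. This subset stays stationary after the accompanying $\dot{\mathbb S}$ if we choose a stage that treats $\bar y$ itself, since it is then a subset of $\dot T$. Such stages occur cofinally, and the rest of the iteration is proper.

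By 2.6 and 2.7(2), the ℵ₁ reals of the ground model form a non-null set. This proves (a).

Lastly, do this over a model with infinitely many Woodin cardinals and a measurable above them. The extension keeps these cardinals, so its $L(\mathbb R)$ satisfies AD. If non(𝓝) = ℵ₁ were Π₂-compact, 0.1 would give a model of ZFC + ψ + non(𝓝) = ℵ₁ in which NS is saturated. This contradicts 2.2. ∎

The same argument applies to forcing axioms. Let Γ be the class of forcings that preserve stationary subsets of ω₁ and keep every non-null set non-null. The axiom FA⁺(Γ) says: given P ∈ Γ, ℵ₁ dense sets and a name for a stationary subset of ω₁, some filter intersects the dense sets and interprets the name as a stationary set.

**2.9 Conclusion.** *FA⁺(Γ) implies that every set of ℵ₁ reals is null.*

*Proof.* By 2.5 and 2.7, the class Γ contains 𝕃 and every $\mathbb P(\bar y,\bar h)$. For fixed δ, the statement $h(y_\delta)\in\mathrm{WO}_\delta$ is Borel in the generic branch. So countably many dense sets ensure that it is true whenever a member of the filter forces it. Applying the axiom to 𝕃 with the name from 2.7(1) gives clause (a) of ψ. Applying it to $\mathbb P(\bar y,\bar h)$ gives clause (b).

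In [FMS], saturation of NS is derived from the forcing axiom for the posets that collapse a maximal antichain to size ℵ₁ with countable conditions and then shoot a club through its diagonal union. These posets preserve stationary sets and add no reals, so they belong to Γ. Now apply 2.2. ∎

**2.10 Discussion.** We have not decided whether two Π₂ sentences, each forceable with non(𝓝) = ℵ₁, can jointly imply non(𝓝) > ℵ₁ in ZFC alone, as happens for CH in [ALM]. The proof of 2.2 uses saturation only to obtain the Π₂ sentence "for every $\bar y$ there is $\bar h$ such that $S(\bar y,\bar h)$ includes a club". So it would suffice to force that sentence together with non(𝓝) = ℵ₁.
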